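\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Ex}{\mathcal{E}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\corank}{corank}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmi}{Theorem}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Hard singular curves and a homotopical Sard theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega(y)$ be the space of horizontal paths from a fixed point $x$ to a point $y$ of a complete subriemannian manifold. Agrachev, Boarotto and Lerario showed that, for generic structures of rank at least three, only normal geodesics affect the homotopy type of the Lebesgue sets of the energy on $\Omega(y)$. We prove a deformation lemma for \emph{every} structure, of any rank, when $y$ belongs to a residual set. It holds although the endpoint map may have no regular values. For arbitrary $y$ we show that singular curves are invisible unless one of them has finite Morse index, and hence is a Goh curve. Corank and strict abnormality play no role. We deduce a Minimax principle, Morse inequalities and Serre's theorem on the existence of infinitely many normal geodesics. An example shows that exceptional endpoints do occur.
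\end{abstract}

\maketitle

\section{Introduction}

\subsection{Horizontal path spaces and singular curves}
Let $M$ be a connected smooth manifold of dimension $m$, with a bracket generating distribution $\Delta$ of rank $d$ and a metric on $\Delta$. Throughout the paper the Carnot--Carath\'eodory distance is complete and a point $x\in M$ is fixed. The horizontal $W^{1,2}$ curves $\gamma:[0,1]\to M$ issuing from $x$ form a Hilbert manifold $\Omega$. It carries the \emph{endpoint map} and the \emph{energy}:
\[
F(\gamma)=\gamma(1),\qquad J(\gamma)=\frac12\int_0^1|\dot\gamma|^2dt.
\]
A curve is \emph{singular} if $d_\gamma F$ is not onto, and its \emph{corank} is the codimension of $\im d_\gamma F$. It is a \emph{normal geodesic} if $d_\gamma J=\lambda d_\gamma F$ for some covector $\lambda$. We write
\[
\Omega(y)=F^{-1}(y),\qquad \Omega(y)^E=\Omega(y)\cap\{J\le E\},\qquad \Omega(y)^{<E}=\Omega(y)\cap\{J<E\}.
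\]

The inclusion of $\Omega(y)$ in the space of all continuous paths from $x$ to $y$ is a weak homotopy equivalence, for every $y$ \cite{BL}. So singular curves do not affect the homotopy groups of the whole fiber. For the Lebesgue sets of $J$, Agrachev, Boarotto and Lerario proved the following. They call a singular curve \emph{soft} if it has corank one, is not a Goh curve and is not normal.

\begin{thmi}[\cite{ABL}]
Suppose that the singular curves with $J\le E_2$ are soft and that $\Omega(y)$ contains no normal geodesic with energy in $[E_1,E_2]$. Then, for each $\epsilon>0$, every map from a compact manifold to $\Omega(y)^{E_2}$ can be deformed inside that set into $\Omega(y)^{E_1+\epsilon}$.
\end{thmi}

For generic structures of rank $d\ge3$ all nonconstant singular curves are soft \cite{CJT}. For other structures one cannot fall back on regular values of $F$. Lerario, Rizzi and Tiberio \cite{LRT} have disproved the Sard conjecture by constructing an endpoint map with no regular value at all, and Wang and Zelenko \cite{WZ} have given an equiregular example.

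\subsection{Hard singular curves and homotopically invisible curves}
Our main result is that singular curves are nevertheless invisible from a generic endpoint. Nothing is assumed about them, or about the rank, the step or the metric.

\begin{thm}[homotopical Sard theorem]\label{thm:sard}
There is a dense $G_\delta$ set $G\subset M$ with the following property. Let $y\in G$ and $E_1<E_2\le\infty$, and suppose that no normal geodesic in $\Omega(y)$ has energy in $(E_1,E_2)$. Then for every $E\in(E_1,E_2)$ the inclusion $\Omega(y)^{<E}\subset\Omega(y)^{<E_2}$ is a homotopy equivalence.
\end{thm}

To treat a given endpoint we single out the singular curves that can be seen. A \emph{multiplier} of $\gamma$ is a nonzero pair $(\lambda,\nu)\in T^*_{\gamma(1)}M\times\{0,1\}$ with $\lambda d_\gamma F=\nu d_\gamma J$. It is \emph{normal} if $\nu=1$ and \emph{abnormal} if $\nu=0$. Its \emph{index} is the negative inertia index of the Hessian of $\nu J-\lambda F$ on $\ker d_\gamma F$.

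\begin{defi}
A singular curve is \emph{hard} if it has an abnormal multiplier of finite index.
\end{defi}

Hard curves satisfy the Goh condition (Section \ref{sec:mult}), so a soft curve is not hard.

\begin{thm}[subriemannian Deformation Lemma]\label{thm:def}
Let $y\in M$ and $E_1\le E_2<\infty$. Suppose that $\Omega(y)^{E_2}$ contains no hard curve, and that no normal geodesic in $\Omega(y)$ has energy in $[E_1,E_2]$. Then the inclusions
\[
\Omega(y)^{<E_1}\subset\Omega(y)^{E_1}\subset\Omega(y)^{E_2}
\]
are weak homotopy equivalences, and $\Omega(y)^{<E_1}\subset\Omega(y)^{<E_2}$ is a homotopy equivalence. In particular every map from a CW-complex to $\Omega(y)^{E_2}$ can be deformed inside that set into $\Omega(y)^{<E_1}$.
\end{thm}

Compared with \cite{ABL}, the conditions on corank and on strict abnormality are gone, the condition on Goh curves is weakened, and no $\epsilon$ is lost. The assumption on hard curves holds for every $y$ if $\Delta$ has step two. It holds for every $y\ne x$ if $\Delta$ has no nonconstant Goh curves, as is the case for an open dense set of distributions of rank $d\ge3$ \cite[Corollary 2.5]{CJT}. In both cases the metric is arbitrary. (When $y=x$ the constant curve must be counted. It is never soft, and it is hard exactly when $\Delta^2_x\ne T_xM$.)

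There is also a statement for each degree separately. An inclusion $Y\subset Z$ is \emph{$k$-connected} if every map $(D^j,\partial D^j)\to(Z,Y)$ with $0\le j\le k$ is homotopic, relative to $\partial D^j$, to a map into $Y$.

\begin{thm}\label{thm:index}
Let $y\in M$ and $E_1<E_2<\infty$. If $\Omega(y)^{<E_1}\subset\Omega(y)^{<E_2}$ is not $k$-connected, then some $\gamma\in\Omega(y)^{<E_2}$ has a multiplier of index at most $k+\corank\gamma$. Either this multiplier is abnormal, or it is normal and $J(\gamma)\ge E_1$.
\end{thm}

\subsection{The calculus of variations on the horizontal path space}
The deformation lemmas give the following existence results.

\begin{thm}[subriemannian Minimax principle]\label{thm:minimax}
Let $X$ be a compact polyhedron, let $f:X\to\Omega(y)$ be continuous, and set
\[
c=\inf_{g\sim f}\max_X J\circ g,
\]
where $\sim$ denotes homotopy in $\Omega(y)$.
\begin{enumerate}
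\item[(a)] If $\Omega(y)^c$ contains no hard curve, then $\Omega(y)$ contains a normal geodesic $\gamma$ of energy exactly $c$, with a normal multiplier of index at most $\dim X+\corank\gamma$.
\item[(b)] If $y\in G$, then $\Omega(y)$ contains normal geodesics with energy arbitrarily close to $c$.
\end{enumerate}
\end{thm}

\begin{thm}[Serre's theorem]\label{thm:serre}
Suppose that $M$ is not contractible, for instance compact. If $y\in G$, or if $\Omega(y)$ contains no hard curve, then $x$ and $y$ are joined by normal geodesics of arbitrarily large energy.
\end{thm}

Morse inequalities are proved in Corollary \ref{cor:morse}. One would like these statements to hold for all structures and all endpoints at once. That is false.

\begin{thm}\label{thm:example}
On $\R^3$ take the complete structure with orthonormal frame
\[
X_1=\partial_1,\qquad X_2=(1+q_1)\partial_2+q_1^2\partial_3.
\]
For $0<L\le1/100$ no normal geodesic, minimizing or not, joins $(0,0,0)$ to $(0,L,0)$. Consequently the conclusions of Theorems \ref{thm:sard}, \ref{thm:def} and \ref{thm:minimax} fail for this pair of points, and that of Theorem \ref{thm:serre} fails on the product with a round sphere.
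\end{thm}

We leave two questions open. The first is whether $G$ can be taken of full measure. This would imply that the image of the exponential map has full measure, a weak form of the minimizing Sard conjecture (see \cite{Rif}). The second is whether Serre's theorem holds for all pairs of points when $M$ is compact and hard curves are present.

\begin{remark}
Serre's theorem on compact subriemannian manifolds was known for regular values of $F$ \cite{BL} and for structures with only soft singular curves \cite{ABL}. A normal form near the least degenerate singular curves of rank two was obtained in \cite{AB}, with a view to Morse theory. For minimizers, our results have well-known antecedents. Rifford and Tr\'elat \cite{RT} and Agrachev \cite{Ag} showed that normal minimizers reach a dense, and then an open dense, set of points. The link between finite index and the Goh condition is due to Agrachev and Sarychev \cite{ASa}. The resulting control of multipliers along minimizers underlies the Lipschitz estimates for the distance in \cite{AL,Rif,RR}, and Lemma \ref{lem:limit} extends that argument to higher index. The idea of correcting the endpoint by second order variations in order to deform Lebesgue sets comes from \cite{ABL}. The structure in Theorem \ref{thm:example} is of the type studied in \cite{Mo,LS}. It is known that the exponential map need not be onto (see \cite[Section 5.4]{FR}), but we give a full proof for this example.
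\end{remark}

\subsection{Structure of the paper}
Section \ref{sec:prel} collects the preliminaries. In Section \ref{sec:descent} we lower the energy near a curve that is neither normal nor hard. In Section \ref{sec:pen} we replace the constraint $F=y$ by a penalty and apply ordinary Morse theory. In Section \ref{sec:flow} we construct the set $G$ and a flow that barely moves endpoints. Theorems \ref{thm:sard}, \ref{thm:def} and \ref{thm:index} are proved in Section \ref{sec:deflem}. The applications and the example are in Section \ref{sec:app}.

\section{Preliminaries}\label{sec:prel}

\subsection{The global chart}\label{sec:chart}
As in \cite{LM,ABL}, we pass from curves to controls. Embed $\Delta$ isometrically in a trivial bundle $M\times\R^l$, and let $X_1,\dots,X_l$ be the orthogonal projections on $\Delta$ of the standard constant sections. For $u\in\U=L^2([0,1],\R^l)$ let $A(u)$ solve $\dot\gamma=\sum u_iX_i(\gamma)$, $\gamma(0)=x$. By completeness it is defined on $[0,1]$. We write $F(u)=F(A(u))$ and $J(u)=\frac12\|u\|^2$, and define $\U(y)$, $\U(y)^E$ and $\U(y)^{<E}$ as for curves.

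The map $A:\U\to\Omega$ is a submersion. It has the smooth section $\mu(\gamma)=\dot\gamma\in L^2([0,1],\R^l)$, and
\[
J(u)=J(A(u))+\tfrac12\|u-\mu(A(u))\|^2 .
\]
Along the segment from $u$ to $\mu(A(u))$ the trajectory is fixed and $J$ does not increase. Hence $A$ is a homotopy equivalence between corresponding Lebesgue sets, open or closed. Moreover $u$ and $A(u)$ have the same corank and the same abnormal multipliers, with the same indices. Normal controls correspond to normal geodesics under $\mu$, again with the same multipliers and indices. It therefore suffices to prove our statements for controls.

\subsection{The endpoint map}
Given $y$, we identify a neighborhood $U$ of $y$ with $\R^m$ so that $y=0$, and work on $F^{-1}(U)$. We identify Hilbert spaces with their duals, so that $d_uJ=u$.

The map $F$ is smooth, and its first two differentials are integral operators whose bounded kernels are built from the flow of $u$ \cite[Chapter 8]{ABB}. If $u_n\rightharpoonup u$, the flows converge locally uniformly together with their space derivatives. Hence $d^2_uF$ is compact, and
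\begin{equation}\label{eq:weak}
u_n\rightharpoonup u\quad\Longrightarrow\quad F(u_n)\to F(u),\quad d_{u_n}F\to d_uF,\quad d^2_{u_n}F\to d^2_uF\ \text{ in norm}.
\end{equation}
The following is an immediate consequence.

\begin{lemma}\label{lem:PS}
Suppose that $u_n\rightharpoonup u\in F^{-1}(U)$, $\lambda_n\to\lambda$ and $\|u_n-\lambda_nd_{u_n}F\|\to0$. Then $u_n\to u$ strongly and $u=\lambda d_uF$.
\end{lemma}

\subsection{Multipliers and the Goh condition}\label{sec:mult}
The index of a multiplier $(\lambda,\nu)$ of $u$ is that of the restriction to $\ker d_uF$ of
\[
Q_{u,\lambda,\nu}(v)=\nu\|v\|^2-\lambda d^2_uF(v,v).
\]
Let $h_i(\lambda)=\langle\lambda,X_i\rangle$ and $h=(h_1,\dots,h_l)$. If $\lambda(t)$ lies over $A(u)$ and solves the adjoint system $\dot\lambda=\sum u_i\vec h_i(\lambda)$, then
\begin{equation}\label{eq:adj}
\lambda(1)d_uF=h(\lambda(\cdot))\in\U.
\end{equation}
Thus abnormal multipliers correspond to nonzero solutions that annihilate $\Delta$. The \emph{Goh condition} asks that $\lambda(t)$ annihilate $\Delta^2=\Delta+[\Delta,\Delta]$ for all $t$.

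An abnormal multiplier of finite index satisfies the Goh condition; see \cite{ASa} and \cite[Chapter 12]{ABB}. The usual argument applies to $L^2$ controls. On $\ker d_uF$ the Hessian is a double integral over $\{s<t\}$, whose kernel is continuous and equals $\pm\langle\lambda(t),[X_i,X_j]\rangle$ on the diagonal. If this matrix is nonzero at some time, then on variations concentrated near that time the integral is close to a signed area, which has infinite index. Restricting to $\ker d_uF$ lowers the index by at most $m$.

\subsection{Normal extremals and the exponential map}
Let $H=\frac12\sum h_i^2$. Its Hamiltonian flow is complete. For $p\in T^*_xM$ let $u(p)(t)=h(e^{t\vec H}p)$, and let
\[
\Ex(p)=F(u(p)),\qquad \lambda(p)=e^{\vec H}p\in T^*_{\Ex(p)}M .
\]
By \eqref{eq:adj}, the pairs $(u(p),\lambda(p))$ are exactly the solutions of $u=\lambda d_uF$. We call them \emph{normal pairs}. Since $J(u(p))=H(p)$, differentiation gives
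\begin{equation}\label{eq:gauss}
d_pH=\lambda(p)\,d_p\Ex .
\end{equation}

\begin{lemma}\label{lem:jacobi}
Let $(u,\lambda)=(u(p),\lambda(p))$ with $\Ex(p)\in U$. Every solution $(v,\lambda')\in\U\times\R^m$ of
\[
v=\lambda' d_uF+\lambda d^2_uF(v,\cdot)
\]
is the derivative of $p\mapsto(u(p),\lambda(p))$ in some direction $p'$. In particular $d_uF\,v=d_p\Ex\,p'$.
\end{lemma}

\begin{proof}
For arbitrary $(u,p)$ let $\lambda_{u,p}(t)$ solve the adjoint system with initial value $p$. The map $(u,p)\mapsto(u,\lambda_{u,p}(1))$ is a change of coordinates. It turns the equation $u-\lambda d_uF=0$ into $u-h(\lambda_{u,p}(\cdot))=0$. The derivative in $u$ of the left side is the identity minus a Volterra operator with bounded kernel, so it is invertible. Hence the normal pairs form a regular level set, parametrized by $p$, and the solutions of the linearized equation are its tangent vectors.
\end{proof}

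\subsection{The cross-section}
The next lemma is a variant of the cross-section of \cite{BL}.

\begin{lemma}\label{lem:retract}
There are a ball $B\subset U$ centered at $y$ and a continuous retraction $r:F^{-1}(B)\to\U(y)$ such that, for all $b,\epsilon>0$,
\[
J(r(u))\le J(u)+\epsilon\qquad\text{if $J(u)\le b$ and $|F(u)|$ is small enough, depending on $b,\epsilon$.}
\]
\end{lemma}

\begin{proof}
We first construct controls $\sigma(z)$ steering $z$ to $y$, continuous in $z$ and with $\sigma(0)=0$. Write $*$ for concatenation and $\bar\omega(t)=-\omega(1-t)$.

By the standard proof of Chow's theorem, for each $j\ge1$ there is a control $\omega_j$ with $\|\omega_j\|\le4^{-j}$ that is regular for the endpoint map based at $y$. Any control of the form $\omega*\bar\omega$ steers each point to itself. The implicit function theorem therefore gives radii $\rho_j\downarrow0$ and continuous maps $v_j(z,z')\in\U$, defined for $|z|,|z'|\le\rho_j$, such that $v_j(z,z)=0$, $\|v_j\|\le4^{-j}$, and $(\omega_j+v_j(z,z'))*\bar\omega_j$ steers $z$ to $z'$.

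For $|z|\le\rho_1$, let $z_j$ be the point of the closed ball of radius $\rho_j$ nearest to $z$, and let $\chi_j=\min\{1,|z|/\rho_{j+1}\}$. If $\chi_j<1$, then $z_j=z_{j+1}$. So in all cases
\[
\big(\chi_j\omega_j+v_j(z_j,z_{j+1})\big)*(\chi_j\bar\omega_j)
\]
steers $z_j$ to $z_{j+1}$. Let $\sigma(z)$ run these controls one after another, the $j$-th on a time interval of length $2^{-j}$. The $j$-th piece has norm $O(2^{j/2}4^{-j})$, so $\sigma$ is continuous. Also $\sigma(0)=0$, and $\sigma(z)$ steers $z=z_1$ to $\lim z_j=y$.

Choose $B$ so that $\|\sigma\|\le1/2$ on $B$. For $u\in F^{-1}(B)$ put $\tau=\|\sigma(F(u))\|$. Let $r(u)$ run $u$ on $[0,1-\tau]$ and then $\sigma(F(u))$ on $[1-\tau,1]$. The second piece has squared norm $\tau$, so $r$ is continuous also where $\tau=0$. It is the identity on $\U(y)$, and $J(r(u))=J(u)/(1-\tau)+\tau/2$.
\end{proof}

As a retract of an open subset of a Hilbert space, $\U(y)$ is an absolute neighborhood retract, and so are its open subsets. A weak homotopy equivalence between such spaces is a homotopy equivalence \cite{Pa2}. This applies to the sets $\U(y)^{<E}$.

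\section{Controls of infinite index: local descent}\label{sec:descent}

This section is needed only to handle closed Lebesgue sets. Its goal is the following statement.

\begin{prop}\label{prop:descent}
Let $u\in\U(y)$ be neither normal nor hard, and let $k\ge0$. There are an open neighborhood $\mathcal W$ of $u$ and $s_0>0$ with this property. For every compact polyhedron $X$ of dimension at most $k$ and every continuous $f:X\to\mathcal W\cap\U(y)$, there is a homotopy $f_s:X\to\U(y)$, $0\le s\le s_0$, with $f_0=f$ and $J\circ f_s\le J\circ f-s$.
\end{prop}

\subsection{Solving the quadratic equation}
Put $N=\ker d_uF$ and $\beta=\frac12d^2_uF$. We use the following fact \cite[Lemma 20.8]{ASk}. Let $q:\R^n\to\R^c$ be a quadratic map such that $\lambda q$ has negative index at least $c$ for every $\lambda\ne0$. Then $q$ has a zero at which its differential is onto.

\begin{lemma}\label{lem:block}
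Suppose that $u$ is not hard. Every closed subspace $N'\subset N$ of finite codimension contains a finite dimensional subspace $V$ for which there is $K>0$ with this property. For every linear map $\ell:\U\to\R^{m+1}$ and every $w\in\R^m$ with $|w|\le1$, there are $\xi\in V\cap\ker\ell$ and $\eta\in\U$ with
\[
d_uF\,\eta+\beta(\xi,\xi)=w,\qquad\|\xi\|,\|\eta\|\le K.
\]
\end{lemma}

\begin{proof}
If $d_uF$ is onto, take $V=0$. Otherwise let $q(\xi)$ be the class of $\beta(\xi,\xi)$ in $C=\R^m/\im d_uF$. For each unit $\lambda\in C^*$, the form $\lambda q$ is negative definite on some subspace of $N'$ of dimension $2m+1$. The same subspace works for nearby $\lambda$. By compactness finitely many subspaces suffice; let $V$ be their sum.

On any subspace $V'\subset V$ of codimension $m+1$, each $\lambda q$ has negative index at least $m\ge\dim C$. So $q|_{V'}$ has a regular zero. By the implicit function theorem and homogeneity, there is $K$ such that $q$ maps the ball of radius $K$ of $V''$ onto a set containing the unit ball of $C$, for all $V''$ near $V'$. The Grassmannian is compact, so a single $K$ works for all $V'$.

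Now take $V'\subset V\cap\ker\ell$ and solve $q(\xi)=[w]$ in $V'$. Then $w-\beta(\xi,\xi)\in\im d_uF$, which gives $\eta\in N^\perp$ with a uniform bound.
\end{proof}

\subsection{Proof of Proposition \ref{prop:descent}}
Applying Lemma \ref{lem:block} repeatedly, choose subspaces $V_{ji}\subset N$, for $0\le j\le k+1$ and $0\le i\le m$, with a common constant $K$ and with $\beta(V_{ji},V_{j'i'})=0$ whenever $(j,i)\neq(j',i')$. This is possible because $\beta$-orthogonality to the previous subspaces is a condition of finite codimension. Let $w_0,\dots,w_m$ be the vertices of a regular simplex inscribed in the unit sphere of $\R^m$. Put $K'=(m+1)(k+2)K$. Since $u$ is not normal, $u\notin N^\perp$, and we can fix $e\in N$ with
\begin{equation}\label{eq:e}
\langle u,e\rangle+K'\|u\|+\tfrac12K'^2\le-2.
\end{equation}

Let $f$ be given, and set $\ell_\theta=(d_{f(\theta)}F,\langle f(\theta),\cdot\rangle):\U\to\R^{m+1}$ for $\theta\in X$. Choose a locally finite triangulation of $X\times(0,1]$ so fine that $\|\ell_\theta-\ell_{\theta'}\|\le s$ whenever $(\theta,s)$ and $(\theta',s')$ lie in the open star of one vertex. Pass to the barycentric subdivision, which has the same property. Label each of its vertices $\alpha=(\theta_\alpha,s_\alpha)$ by the dimension $j(\alpha)\le k+1$ of the simplex of which it is the barycenter. Let $\rho_\alpha$ be the barycentric coordinates. At each point, the vertices with $\rho_\alpha>0$ have distinct labels.

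Let $\xi_{\alpha i},\eta_{\alpha i}$ be given by Lemma \ref{lem:block} for $V=V_{j(\alpha)i}$, $\ell=\ell_{\theta_\alpha}$ and $w=w_i$. For $t$ in the simplex
\[
T=\Big\{t\in\R^{m+1}:\ \sum t_i=1,\ t_i\ge\tfrac1{2(m+1)}\Big\}
\]
define
\[
\xi=\sum_{\alpha,i}\sqrt{\rho_\alpha t_i}\,\xi_{\alpha i},\qquad\eta=\sum_{\alpha,i}\rho_\alpha t_i\,\eta_{\alpha i},\qquad v=f(\theta)+\sqrt s\,\xi+s(\eta+e).
\]
These are continuous in $(\theta,s,t)$ for $s>0$, and smooth in $t$. We have $\|\xi\|,\|\eta\|\le K'$, and by $\beta$-orthogonality
\[
d_uF\,\eta+\beta(\xi,\xi)=\sum t_iw_i.
\]
Moreover $\ell_\theta\xi=O(s)$. Here and below the estimates hold in $C^1(T)$, with constants independent of $X$ and $f$.

Put $\delta=\|f(\theta)-u\|+\sqrt s$. Since $F(f(\theta))=0$ and $d_uF\,e=0$, Taylor's formula at $f(\theta)$ gives, for small $\delta$,
\begin{align*}
\frac{F(v)}s&=\frac{d_{f(\theta)}F\,\xi}{\sqrt s}+d_{f(\theta)}F(\eta+e)+\frac12d^2_{f(\theta)}F(\xi,\xi)+O(\sqrt s)\\
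&=\sum t_iw_i+O(\delta).
\end{align*}
The map $t\mapsto\sum t_iw_i$ is an affine bijection from $T$ onto a neighborhood of $0$. If $\mathcal W$ and $s_0$ are small, the contraction principle gives a unique $t=t(\theta,s)\in T$ with $F(v)=0$, and it is continuous for $0<s\le s_0$. Let $f_s(\theta)$ be the corresponding $v$. As $\|f_s-f\|=O(\sqrt s)$, the homotopy extends continuously by $f_0=f$. Finally, by \eqref{eq:e},
\begin{align*}
J(v)-J(f(\theta))&=\sqrt s\,\langle f(\theta),\xi\rangle+s\langle f(\theta),\eta+e\rangle+\tfrac s2\|\xi\|^2+O(s^{3/2})\\
&\le s(-2+O(\delta)).
\end{align*}
This is at most $-s$ after shrinking $\mathcal W$ and $s_0$. \qed

\begin{cor}\label{cor:closed}
If no control in $\U(y)\cap\{J=E\}$ is normal or hard, then $\U(y)^{<E}\subset\U(y)^E$ is a weak homotopy equivalence.
\end{cor}

\begin{proof}
It suffices to deform any $f:D^k\to\U(y)^E$ into $\U(y)^{<E}$ without increasing $J$ at any point. Cover the compact set $Z=\{J\circ f=E\}$ by the interiors of finitely many compact polyhedra $Y_i\subset D^k$, each mapped by $f$ into a neighborhood $\mathcal W_i$ given by Proposition \ref{prop:descent}. Choose continuous $\chi_i:D^k\to[0,1]$, supported in the interior of $Y_i$, with $\sum\chi_i>0$ on $Z$.

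Apply the proposition to $f|_{Y_1}$ and replace $f(\theta)$ by $f_{s\chi_1(\theta)}(\theta)$ on $Y_1$. Take $s>0$ so small that every $Y_i$ is still mapped into $\mathcal W_i$. Then do the same on $Y_2$, and so on. At the end $J<E$ everywhere.
\end{proof}

\section{The penalized energy}\label{sec:pen}

\subsection{A sequence of Morse functions}
For $n\ge1$ define $\Psi_n:\Ex^{-1}(U)\to\R^m$ by $\Psi_n(p)=\Ex(p)+\lambda(p)/n$. By the finite dimensional Sard theorem, it has a regular value $z_n$ with $|z_n|\le1/n$. On $F^{-1}(U)$ consider
\[
\Phi_n(u)=J(u)+\frac n2|F(u)-z_n|^2 .
\]
Its critical points are the $u$ with
\[
u=\lambda d_uF,\qquad\lambda=-n(F(u)-z_n).
\]
They are thus normal controls, and they correspond bijectively to the points of $\Psi_n^{-1}(z_n)$. At a critical point,
\begin{equation}\label{eq:hess}
\Phi_n(u)=J(u)+\frac{|\lambda|^2}{2n},\qquad d^2_u\Phi_n(v,v)=Q_{u,\lambda,1}(v)+n|d_uF\,v|^2 .
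\end{equation}
In particular the index of the normal pair $(u,\lambda)$ is at most the Morse index of $u$.

\begin{lemma}\label{lem:morse}
The sets $\{\Phi_n\le b\}$ are closed in $\U$, the function $\Phi_n$ satisfies the Palais--Smale condition, and its critical points are nondegenerate.
\end{lemma}

\begin{proof}
On $\{\Phi_n\le b\}$ the control $u$ is bounded and $F(u)$ stays in a compact subset of $U$. This gives the first assertion, and the second follows from Lemma \ref{lem:PS}.

The Hessian is the identity plus a compact operator, so it remains to show that it has no kernel. If $v$ is in the kernel, then $(v,-n\,d_uF\,v)$ solves the equation of Lemma \ref{lem:jacobi}. The corresponding $p'$ satisfies $d\Psi_n\,p'=d_uF\,v-d_uF\,v=0$. Since $z_n$ is a regular value, $p'=0$, and so $v=0$.
\end{proof}

Classical Morse theory \cite{Pa1,Ch} therefore applies. If $a<b$ are regular values, then $\{\Phi_n\le b\}$ is obtained from $\{\Phi_n\le a\}$, up to homotopy, by attaching finitely many cells. There is one $j$-cell for each critical point of Morse index $j$ with value in $(a,b)$.

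Fix $b>0$. On $\{\Phi_n\le b\}$ we have $|F|\le\sqrt{2b/n}+1/n$. By Lemma \ref{lem:retract} there are positive numbers $\epsilon_n\to0$ such that, for large $n$,
\begin{equation}\label{eq:compare}
\Phi_n\le J+\epsilon_n\ \text{ on }\U(y),\qquad J\circ r\le\Phi_n+\epsilon_n\ \text{ on }\{\Phi_n\le b\}.
\end{equation}

\begin{prop}\label{prop:crit}
Suppose that $a<b<\infty$ and that $\U(y)^{<a}\subset\U(y)^{<b}$ is not $k$-connected. Then there is $b'<b$ such that, for all large $n$, the function $\Phi_n$ has a critical point of Morse index at most $k$ with value in $[a-2\epsilon_n,b']$.
\end{prop}

\begin{proof}
Let $f:(D^j,\partial D^j)\to(\U(y)^{<b},\U(y)^{<a})$, with $j\le k$, be a map that cannot be deformed into $\U(y)^{<a}$ relative to the boundary. Choose $a<b''<b'<b$ with $\max J\circ f<b''$. Take regular values $a_n\in(a-2\epsilon_n,a-\epsilon_n)$ and $b_n\in(b'',b')$ of $\Phi_n$. By \eqref{eq:compare} and compactness, for large $n$ the map $f$ sends $(D^j,\partial D^j)$ into $(\{\Phi_n\le b_n\},\{\Phi_n\le a_n\})$.

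Suppose that all critical points between these two levels have Morse index greater than $k$. Then $f$ can be deformed into $\{\Phi_n\le a_n\}$, inside $\{\Phi_n\le b_n\}$ and relative to $\partial D^j$. Compose this homotopy with $r$. The result starts at $f$, fixes $\partial D^j$, stays in $\U(y)^{b'+\epsilon_n}$ and ends in $\U(y)^{<a}$. This is impossible once $b'+\epsilon_n<b$.
\end{proof}

\subsection{Passing to the limit}

\begin{lemma}\label{lem:limit}
Let $(u_n,\lambda_n)$ be normal pairs of index at most $k$, with $J(u_n)$ bounded and $F(u_n)\to y$. Along a subsequence $u_n\rightharpoonup u\in\U(y)$, and one of the following holds.
\begin{enumerate}
\item[(i)] $\lambda_n\to\lambda$, $u_n\to u$ strongly, and $(u,\lambda)$ is a normal pair of index at most $k+\corank u$.
\item[(ii)] $|\lambda_n|\to\infty$, and $u$ has an abnormal multiplier of index at most $k+\corank u$. In particular $u$ is hard.
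\end{enumerate}
\end{lemma}

\begin{proof}
Pass to a subsequence along which $u_n\rightharpoonup u$. If $\lambda_n$ is bounded, we may assume that $\lambda_n\to\lambda$, and Lemma \ref{lem:PS} applies; put $\nu_n=\nu=1$. Otherwise we may assume that $\nu_n=1/|\lambda_n|\to\nu=0$ and $\nu_n\lambda_n\to\lambda\ne0$. In both cases \eqref{eq:weak} shows that $(\lambda,\nu)$ is a multiplier of $u$, and that $\nu_nQ_{u_n,\lambda_n,1}\to Q=Q_{u,\lambda,\nu}$ in norm.

Let $c=\corank u$, and suppose that $Q$ is negative definite on a subspace $V\subset\ker d_uF$ of dimension $k+c+1$. The space $W=(\ker d_uF)^\perp$ has dimension $m-c$. Hence
\[
V_n=(V\oplus W)\cap\ker d_{u_n}F
\]
has dimension at least $k+1$. Any limit of unit vectors $v_n\in V_n$ lies in $(V\oplus W)\cap\ker d_uF=V$. So $Q_{u_n,\lambda_n,1}$ is negative definite on $V_n$ for large $n$, which contradicts the bound on the index.
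\end{proof}

\section{Generic endpoints: gradient flow}\label{sec:flow}

\subsection{The residual set}
The following fact is in the spirit of \cite{Ag}, where the existence of regular points of $\Ex$ is proved.

\begin{lemma}\label{lem:dense}
The regular points of $\Ex$ are dense in $T^*_xM$.
\end{lemma}

\begin{proof}
Otherwise $\Ex$ has constant rank $j<m$ on a nonempty open set $O$. Shrinking $O$, we may assume that $\Ex$ is a submersion of $O$ onto a submanifold $S$ of dimension $j$. The submanifold $\Lambda=e^{\vec H}(O)\subset T^*M$ is Lagrangian and projects onto $S$.

Fix $q\in S$, and let $S_q^\perp\subset T^*_qM$ be the annihilator of $T_qS$. At each point of $\Lambda_q=\Lambda\cap T^*_qM$, the vertical vectors from $S_q^\perp$ are skew-orthogonal to $\Lambda$, and hence tangent to it. Since $\Lambda_q$ has dimension $m-j=\dim S_q^\perp$, it is locally an open subset of an affine space $\lambda+S_q^\perp$.

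By \eqref{eq:gauss} and conservation of $H$, the function $H$ is locally constant on $\Lambda_q$. So for $\zeta\in S_q^\perp$ the polynomial $t\mapsto H(\lambda+t\zeta)$ is constant. Its leading coefficient $H(\zeta)$ vanishes, which means that $\zeta$ annihilates $\Delta_q$. Therefore $\Delta_q\subset T_qS$ for all $q\in S$. This contradicts the bracket generating condition.
\end{proof}

For $a<b$ let $O_{a,b}$ be the image under $\Ex$ of the set of regular points $p$ with $a<H(p)<b$. This set is open, so its boundary is closed and nowhere dense. By Baire's theorem,
\[
G=M\setminus\bigcup_{a,b\in\mathbb Q,\ a<b}\partial O_{a,b}
\]
is a dense $G_\delta$.

\begin{cor}\label{cor:gap}
Let $y\in G$ and $E_1<a<b<E_2$. Suppose that no normal geodesic ending at $y$ has energy in $(E_1,E_2)$. Then no normal geodesic ending in a suitable neighborhood of $y$ has energy in $[a,b]$.
\end{cor}

\begin{proof}
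Choose rationals $a'\in(E_1,a)$ and $b'\in(b,E_2)$. By assumption $y\notin O_{a',b'}$, and so $y\notin\overline{O_{a',b'}}$ because $y\in G$. By Lemma \ref{lem:dense}, this closure contains $\Ex(\{a'<H<b'\})$.
\end{proof}

\subsection{A flow that barely moves endpoints}
We follow the gradient of $J$ for a metric in which moving the endpoint is expensive, and then return to the fiber by means of $r$.

\begin{prop}\label{prop:flow}
Let $a<b$. Suppose that no normal geodesic ending in some neighborhood of $y$ has energy in $[a,b]$. Then for every $\epsilon>0$ there is a homotopy $g_s:\U(y)^b\to\U(y)^{b+\epsilon}$, $0\le s\le1$, such that $g_0$ is the inclusion, every $g_s$ fixes $\U(y)^a$ pointwise, and $g_1$ takes values in $\U(y)^{a+\epsilon}$.
\end{prop}

\begin{proof}
Choose $\delta>0$ so small that the ball $\{|z|\le\delta\}$ lies in $B$ and in the given neighborhood, and that $J(r(u))\le J(u)+\epsilon$ when $J(u)\le b$ and $|F(u)|\le\delta$. Fix $R>(b-a)/\delta$. The set
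\[
\mathcal D=\{u\in F^{-1}(U):\ a\le J(u)\le b,\ |F(u)|\le\delta\}
\]
is closed and bounded, and contains no normal control. By Lemma \ref{lem:PS} there is $\kappa>0$ such that
\begin{equation}\label{eq:kappa}
\|u-\lambda d_uF\|\ge\kappa\qquad\text{for all }u\in\mathcal D,\ |\lambda|\le R.
\end{equation}

Put $n=R^2/\kappa^2$. For $u\in F^{-1}(U)$ write $P=d_uF$ and define
\[
w=(1+nP^*P)^{-1}u,\qquad\lambda=nPw,\qquad q=\langle u,w\rangle .
\]
Then $w=u-\lambda d_uF$ and $q=\|w\|^2+|\lambda|^2/n$. On $\mathcal D$ we have $q\ge\kappa^2$: this follows from \eqref{eq:kappa} if $|\lambda|\le R$, and from the choice of $n$ otherwise. Hence the vector field $Y=-w/q$ is smooth near $\mathcal D$, and on $\mathcal D$ it satisfies
\[
d_uJ\,Y=-1,\qquad\|Y\|\le\frac1{\sqrt q}\le\frac1\kappa,\qquad|d_uF\,Y|=\frac{|\lambda|}{nq}\le\frac1{\sqrt{nq}}\le\frac1R.
\]

Let $\phi_t$ be the flow of $Y$, and let $u\in\U(y)$ with $a\le J(u)\le b$. As long as $\phi_t(u)$ stays in $\mathcal D$, it has bounded speed and
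\[
J(\phi_t(u))=J(u)-t,\qquad|F(\phi_t(u))|\le t/R<\delta .
\]
So it exists and stays in $\mathcal D$ up to time $J(u)-a$. Set $g_s(u)=r(\phi_{s(J(u)-a)}(u))$ if $J(u)\ge a$, and $g_s(u)=u$ if $J(u)\le a$. This homotopy has the required properties.
\end{proof}

\section{The deformation lemmas}\label{sec:deflem}

By Section \ref{sec:chart} we may work with controls.

\begin{proof}[Proof of Theorem \ref{thm:sard}]
Let $f:(D^j,\partial D^j)\to(\U(y)^{<E_2},\U(y)^{<E})$. By compactness there are $a\in(E_1,E)$ and $b\in(E,E_2)$ with $J\circ f\le b$ on $D^j$ and $J\circ f\le a$ on $\partial D^j$. By Corollary \ref{cor:gap}, Proposition \ref{prop:flow} applies. Take $\epsilon$ with $a+\epsilon<E$ and $b+\epsilon<E_2$. Then $g_s\circ f$ deforms $f$ into $\U(y)^{<E}$, inside $\U(y)^{<E_2}$ and relative to $\partial D^j$. So the inclusion is a weak homotopy equivalence. Both spaces are absolute neighborhood retracts, so it is a homotopy equivalence.
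\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:index}]
Let $u_n$ be the critical points given by Proposition \ref{prop:crit} for $a=E_1$ and $b=E_2$, with their multipliers $\lambda_n$. These are normal pairs of index at most $k$, with $J(u_n)\le b'<E_2$ and $F(u_n)\to y$. Lemma \ref{lem:limit} gives a control $u\in\U(y)^{b'}$ with a multiplier of index at most $k+\corank u$. In case (ii) this multiplier is abnormal. In case (i) it is normal, and \eqref{eq:hess} gives $J(u)=\lim\Phi_n(u_n)\ge E_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:def}]
By Theorem \ref{thm:index}, the inclusion $\U(y)^{<E_1}\subset\U(y)^{<E_2}$ is $k$-connected for every $k$. It is therefore a homotopy equivalence. By Corollary \ref{cor:closed}, the inclusions $\U(y)^{<E_i}\subset\U(y)^{E_i}$ are weak homotopy equivalences for $i=1,2$. The same then holds for $\U(y)^{<E_1}\subset\U(y)^{E_2}$ and for $\U(y)^{E_1}\subset\U(y)^{E_2}$. The last assertion is the usual cell by cell compression.
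\end{proof}

\section{Applications}\label{sec:app}

\subsection{The Minimax principle}

\begin{proof}[Proof of Theorem \ref{thm:minimax}]
Let $k=\dim X$. For every $\epsilon>0$, the inclusion $\Omega(y)^{<c}\subset\Omega(y)^{<c+\epsilon}$ fails to be $k$-connected. Otherwise a map $g\sim f$ with $\max J\circ g<c+\epsilon$ could be compressed below the level $c$. Together with Theorem \ref{thm:sard}, this proves (b).

For (a), apply Proposition \ref{prop:crit} with $a=c$ and $b=c+1/i$. We obtain $n_i\to\infty$ and critical points $u_i$ of $\Phi_{n_i}$, of Morse index at most $k$, with $\Phi_{n_i}(u_i)\to c$. Their weak limits lie in $\U(y)^c$, so case (ii) of Lemma \ref{lem:limit} is excluded. In case (i) the limit has energy $c$, by \eqref{eq:hess}.
\end{proof}

\subsection{Serre's theorem}
We use the following result of Serre \cite[Chapter IV]{Se}. If a simply connected manifold has nonzero reduced homology over a field, then its loop space has nonzero homology over that field in infinitely many degrees.

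\begin{proof}[Proof of Theorem \ref{thm:serre}]
Suppose that the normal geodesics in $\Omega(y)$ have bounded energy. By Theorem \ref{thm:sard} or Theorem \ref{thm:def}, the inclusion $\Omega(y)^{<E}\subset\Omega(y)$ is a weak homotopy equivalence for large $E$. By \cite{BL}, so is the inclusion of $\Omega(y)^{<E}$ in the space $\mathcal P$ of continuous paths from $x$ to $y$.

By completeness and the Arzel\`a--Ascoli theorem, $\Omega(y)^{<E}$ is relatively compact in $\mathcal P$. Since $\mathcal P$ has the homotopy type of a CW-complex, the inclusion factors up to homotopy through a finite complex. So the total homology of $\mathcal P$ is finite dimensional over every field.

In degree zero this says that $\pi_1(M)$ is finite. Each component of $\mathcal P$ is homotopy equivalent to the loop space of the universal cover $\widetilde M$. By Serre's result $\widetilde M$ is acyclic over every field, hence contractible. A nontrivial finite group cannot act freely on a contractible manifold. Thus $M=\widetilde M$ is contractible, contrary to the assumption.
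\end{proof}

\subsection{Morse inequalities}
Almost every $y\in M$ is a regular value of $\Ex$. Since $\im d_p\Ex\subset\im d_{u(p)}F$, a normal geodesic ending at such a point is not singular. It therefore has a single multiplier and a well defined index. The fiber $\Omega(y)$ may still contain singular curves.

\begin{cor}\label{cor:morse}
Let $y$ be a regular value of $\Ex$, and suppose that $\Omega(y)^E$ contains no hard curve. Then the number $N_k$ of normal geodesics of index $k$ in $\Omega(y)^{<E}$ is finite, and over any field
\[
N_k\ge\dim H_k(\Omega(y)^{<E}).
\]
\end{cor}

\begin{proof}
By Lemma \ref{lem:limit} the multipliers of these geodesics are bounded, and hence so are their initial covectors. The latter lie in the closed discrete set $\Ex^{-1}(y)$, so $N_k<\infty$.

Take $N$ independent classes in $H_k(\U(y)^{<E})$. They are represented in $\U(y)^{E'}$ for some $E'<E$. Fix $E'<E''<E'''<E$ and regular values $e_n\in(E'',E''')$ of $\Phi_n$. By \eqref{eq:compare}, for large $n$ the representing cycles lie in $\{\Phi_n\le e_n\}$, and $r$ maps this set into $\U(y)^{<E}$. So they are independent in $H_k(\{\Phi_n\le e_n\})$. Hence $\Phi_n$ has $N$ distinct critical points of Morse index $k$ in that set.

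By Lemma \ref{lem:limit}, along a subsequence these converge with their multipliers to normal pairs in $\U(y)^{<E}$ of index at most $k$. The limits are distinct. Indeed $\Psi_n\to\Ex$ locally in $C^1$, so for large $n$ the map $\Psi_n$ is injective on a fixed neighborhood of each point of $\Ex^{-1}(y)$.

It remains to see that the index $j$ of such a limit $(u,\lambda)$ is at least $k$. By Lemma \ref{lem:jacobi}, the form $Q=Q_{u,\lambda,1}$ is nondegenerate on $\ker d_uF$. Its $Q$-orthogonal complement is finite dimensional, and $d_uF$ is injective there. So for large $n_0$ the form $Q+n_0|d_uF|^2$ is nondegenerate of index $j$. The same holds for the corresponding form at nearby pairs. By \eqref{eq:hess}, the Hessian of $\Phi_n$ dominates that form for $n\ge n_0$. Hence $k\le j$.
\end{proof}

\subsection{An exceptional endpoint}

\begin{proof}[Proof of Theorem \ref{thm:example}]
The fields $X_1,X_2$ are everywhere independent, and together with $[X_1,X_2]=\partial_2+2q_1\partial_3$ and $[X_1,[X_1,X_2]]=2\partial_3$ they span $\R^3$. Curves of bounded length from the origin stay in a bounded set, so the structure is complete.

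Suppose that a normal geodesic of length $\ell$ joins the two points, and parametrize it by arclength. Write $\xi=q_1$. The momenta $p_2,p_3$ are constant. With $h(\xi)=p_2(1+\xi)+p_3\xi^2$, Hamilton's equations give
\[
\dot\xi^2+h^2=1,\qquad\ddot\xi=-hh',\qquad\dot q_2=(1+\xi)h,\qquad\dot q_3=\xi^2h .
\]
The boundary conditions are $\xi(0)=\xi(\ell)=0$, $\int(1+\xi)h\,dt=L$ and $\int\xi^2h\,dt=0$. Also $|p_2|=|h(0)|\le1$. Put $D=\int\dot\xi^2dt$. Then
\[
\int h^2dt=p_2L\le L,\qquad D=\int\xi hh'\,dt=p_2\int\xi h\,dt .
\]
Let $w$ be the length of the interval $\Sigma$ swept by $\xi$. Since $0\in\Sigma$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:upper}
\ell\le D+L,\qquad D\le w\sqrt{\ell L}.
\end{equation}

We have $w>0$, since $\xi\equiv0$ would give $p_2^2=1$ and $\ddot\xi=-1$. On $\Sigma$ the quadratic polynomial $h$ satisfies $|h|\le1$. It equals $\pm1$ at a nonzero endpoint of $\Sigma$, where $\dot\xi=0$. It vanishes somewhere on $\Sigma$, because $\int\xi^2h\,dt=0$. By Markov's inequality for polynomials, $|h'|\le8/w$ on $\Sigma$. So $\Sigma$ contains an interval of length $w/16$ on which $|h|\ge1/2$, and another on which $|h|\le1/2$. Since $\xi$ crosses both and $|\dot\xi|=\sqrt{1-h^2}\le1$,
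\begin{equation}\label{eq:lower}
L\ge\int h^2|\dot\xi|\,dt\ge\frac w{64},\qquad D=\int\sqrt{1-h^2}\,|\dot\xi|\,dt\ge\frac{\sqrt3}2\cdot\frac w{16}>\frac w{20}.
\end{equation}

If $D\ge L$, then $\ell\le2D$, and \eqref{eq:upper} and \eqref{eq:lower} give $D\le2w^2L\le2(0.64)^2L<L$. This is a contradiction. If $D<L$, then $\ell<2L$, and \eqref{eq:upper} gives $D\le\sqrt2\,Lw<w/20$. This contradicts \eqref{eq:lower}. So there is no such geodesic.

The Lebesgue sets of $\Omega(y)$ are empty for small energy and nonempty for large energy. Hence the conclusions of Theorems \ref{thm:sard} and \ref{thm:def} fail, as does that of Theorem \ref{thm:minimax} with $X$ a point. Finally, a normal geodesic of $\R^3\times S^j$ projects to a normal geodesic of $\R^3$. So for each $j\ge1$ this complete, noncontractible manifold has pairs of points that no normal geodesic joins.
\end{proof}

\begin{thebibliography}{99}

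\bibitem{Ag} A. Agrachev, \emph{Any sub-Riemannian metric has points of smoothness}, Dokl. Math. 79 (2009), 45--47.

\bibitem{ABB} A. Agrachev, D. Barilari, U. Boscain, \emph{A comprehensive introduction to sub-Riemannian geometry}, Cambridge University Press, 2020.

\bibitem{AB} A. Agrachev, F. Boarotto, \emph{Structure of the endpoint map near nice singular curves}, arXiv:1810.12662.

\bibitem{ABL} A. Agrachev, F. Boarotto, A. Lerario, \emph{Homotopically invisible singular curves}, Calc. Var. Partial Differential Equations 56 (2017); arXiv:1603.08937.

\bibitem{AL} A. Agrachev, P. Lee, \emph{Optimal transportation under nonholonomic constraints}, Trans. Amer. Math. Soc. 361 (2009).

\bibitem{ASk} A. Agrachev, Yu. Sachkov, \emph{Control theory from the geometric viewpoint}, Springer, 2004.

\bibitem{ASa} A. Agrachev, A. Sarychev, \emph{Abnormal sub-Riemannian geodesics: Morse index and rigidity}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 13 (1996).

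\bibitem{BL} F. Boarotto, A. Lerario, \emph{Homotopy properties of horizontal path spaces and a theorem of Serre in subriemannian geometry}, Comm. Anal. Geom. 25 (2017); arXiv:1502.07452.

\bibitem{Ch} K.-C. Chang, \emph{Infinite dimensional Morse theory and multiple solution problems}, Birkh\"auser, 1993.

\bibitem{CJT} Y. Chitour, F. Jean, E. Tr\'elat, \emph{Genericity results for singular curves}, J. Differential Geom. 73 (2006).

\bibitem{FR} A. Figalli, L. Rifford, \emph{Mass transportation on sub-Riemannian manifolds}, Geom. Funct. Anal. 20 (2010); arXiv:0803.2917.

\bibitem{LM} A. Lerario, A. Mondino, \emph{Homotopy properties of horizontal loop spaces and applications to closed sub-riemannian geodesics}, arXiv:1509.07000.

\bibitem{LRT} A. Lerario, L. Rizzi, D. Tiberio, \emph{A sub-Riemannian endpoint map with no regular values}, arXiv:2609.05991.

\bibitem{LS} W. Liu, H. Sussmann, \emph{Shortest paths for sub-Riemannian metrics on rank-two distributions}, Mem. Amer. Math. Soc. 118 (1995).

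\bibitem{Mo} R. Montgomery, \emph{Abnormal minimizers}, SIAM J. Control Optim. 32 (1994).

\bibitem{Pa1} R. Palais, \emph{Morse theory on Hilbert manifolds}, Topology 2 (1963).

\bibitem{Pa2} R. Palais, \emph{Homotopy theory of infinite dimensional manifolds}, Topology 5 (1966).

\bibitem{Rif} L. Rifford, \emph{Subdifferentials and minimizing Sard conjecture in sub-Riemannian geometry}, J. \'Ec. polytech. Math. 10 (2023).

\bibitem{RT} L. Rifford, E. Tr\'elat, \emph{Morse--Sard type results in sub-Riemannian geometry}, Math. Ann. 332 (2005).

\bibitem{RR} L. Rizzi, G. Rovelli, \emph{Topology and regularity of small sub-Riemannian balls under an index condition}, arXiv:2610.38962.

\bibitem{Se} J.-P. Serre, \emph{Homologie singuli\`ere des espaces fibr\'es. Applications}, Ann. of Math. 54 (1951).

\bibitem{WZ} B. Wang, I. Zelenko, \emph{An equiregular counterexample to the Sard conjecture for sub-Riemannian endpoint maps}, arXiv:2610.24080.

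\end{thebibliography}

\end{document}
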